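\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\def\p{\partial}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\Ric{{\rm Ric}}
\def\Rm{{\rm Rm}}
\def\tw{\widetilde\omega}
\def\e{\varepsilon}
\def\N{\mathcal N}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Sharp Rate and H\"older Limit for K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Z. Zhang showed that at a finite time singularity of the K\"ahler-Ricci flow, the metric potential converges to a function of minimal singularities. We determine the rate of this convergence at every point, from above and from below. The new ingredient is a Type I lower bound for the scalar curvature on the whole null locus. For the more general flows of K\"ahler-Ricci type, we prove that the limit is H\"older continuous whenever the limiting class comes from a K\"ahler space with klt singularities. The same argument gives the H\"older continuity of K\"ahler-Einstein potentials on all compact klt K\"ahler spaces.
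\end{abstract}

\section{Introduction}

Fix a closed connected K\"ahler manifold $(X,\omega_0)$ of dimension $n\ge2$. Our subject is the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\p\tw}{\p t}=-\Ric(\tw)-\tw,\qquad \tw(0)=\omega_0,
\end{equation}
together with the flow of K\"ahler-Ricci type
\begin{equation}\label{gkrf}
\frac{\p\tw}{\p t}=-\Ric(\tw)-\tw+\Ric(\Omega)+\omega_\infty,\qquad \tw(0)=\omega_0 .
\end{equation}
Here $\Omega$ is a smooth volume form and $\omega_\infty$ is any smooth closed real $(1,1)$-form. The choice $\omega_\infty=-\Ric(\Omega)$ gives (\ref{krf}). With $\omega_t=\omega_\infty+e^{-t}(\omega_0-\omega_\infty)$, one has $\tw(t)=\omega_t+\ddb u$, where
\begin{equation}\label{ma}
\dot u=\log\frac{(\omega_t+\ddb u)^n}{\Omega}-u,\qquad u(\cdot,0)=0 .
\end{equation}
The solution exists until the first time $T$ at which $[\omega_t]$ is not K\"ahler \cite{TZ}. We always assume $T<\infty$. The null locus $\N$ is the union of the irreducible subvarieties $V$ of positive dimension with $\int_V\omega_T^{\dim V}=0$. It is nonempty, and it equals $X$ in the collapsed case $[\omega_T]^n=0$.

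\vspace{0.1in}

The main theorem of Zhang \cite{Z} states that $u(t)$ essentially decreases to an $\omega_T$-plurisubharmonic (psh) function $u(T)$ of minimal singularities. It is proved for (\ref{krf}) and extended to (\ref{gkrf}) in Section 4 of that paper.

For (\ref{krf}), much more is now known. Collins and Tosatti \cite{CT} showed that the singularities form exactly along $\N$. By Hacon and Xie \cite[Theorem 1.4]{HX},
\begin{equation}\label{semi}
[\omega_T]=f^*[\omega_Y],
\end{equation}
where $f:X\to Y$ is a surjective holomorphic map with connected fibres onto a compact normal space with a K\"ahler form $\omega_Y$. Using this, Jian and Song (\cite[Theorem 1.1]{JS1}, \cite[Theorem 1.1]{JS2}) proved
\begin{equation}\label{js}
|R|\le\frac C{T-t},\qquad {\rm diam}_{\tw(t)}f^{-1}(y)\le C\sqrt{T-t}\quad\text{for all }y\in Y,
\end{equation}
where $R$ is the scalar curvature and distances are measured in $X$. They deduced that $u(T)$ is H\"older continuous and that $|u(t)-u(T)|\le C(T-t)(1+|\log(T-t)|)$.

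These are upper bounds. Our first result supplies matching lower bounds, and so gives the true rate at every point. Let $d_\N$ be the $\omega_0$-distance to $\N$, and set
$$\Theta(x,t)=\log^+\frac1{T-t+d_\N(x)} .$$

\begin{theorem}\label{A}
For the flow (\ref{krf}) with $T<\infty$, there are $c,C>0$ such that on $X\times[0,T)$,
$$c\,\Theta-C\le\frac{u(t)-u(T)}{T-t}\le C\,\Theta+C,\qquad c\,\Theta-C\le-\dot u\le C\,\Theta+C .$$
Moreover, for all $t$ close to $T$ we have $R\ge c/(T-t)$ at every point of $\N$.
\end{theorem}

Thus the limiting volume density is pinched between two positive powers of $d_\N$. In particular, $\N$ is both the set where $\dot u\to-\infty$ and the set of points near which $\dot u$ has no uniform lower bound. This proves \cite[Conjecture 5.2]{Z} for the flow (\ref{krf}). It was known that $R$ is unbounded near each point of $\N$ \cite{CT}. A Type I lower bound at singular points was obtained by Enders, M\"uller and Topping \cite{EMT} assuming a Type I bound for the full curvature tensor, an assumption now verified for surfaces (see \cite{CCHZ}).

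\vspace{0.1in}

The proof of (\ref{js}) rests on Perelman's entropy and Bamler's compactness theory, which are not available for (\ref{gkrf}). For that flow $[\omega_T]$ can be any class on the boundary of the K\"ahler cone, and $u(T)$ can be unbounded \cite[Section 4]{Z}. Our second result shows that the H\"older continuity of the limit follows from a condition on the limiting class alone. Spaces \emph{of klt type} are defined in Definition \ref{klt}. They include every $Y$ for which $(Y,\Delta)$ is klt for some effective $\mathbb Q$-divisor $\Delta$, and every $Y$ which arises from (\ref{krf}).

\begin{theorem}\label{B}
Consider the flow (\ref{gkrf}) with $T<\infty$, and assume (\ref{semi}) with $Y$ of klt type. Then $u(T)$ is H\"older continuous on $X$ and $u(t)\to u(T)$ uniformly. If also $[\omega_T]^n>0$, the convergence takes place in $C^\gamma(X)$ for some $\gamma>0$, and for $t$ close to $T$,
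$$|u(t)-u(T)|\le C(T-t)|\log(T-t)|,\qquad (T-t)^C\omega_0\le\tw(t)\le(T-t)^{-C}\omega_0 .$$
\end{theorem}

The proof applies equally to the elliptic equation.

\begin{corollary}\label{C}
Let $(Y,\omega_Y)$ be a compact normal K\"ahler space of klt type. Let $\phi$ be a bounded $\omega_Y$-psh function whose Monge-Amp\`ere measure has $L^p$ density, $p>1$, on a K\"ahler resolution of $Y$. Then $\phi$ is H\"older continuous with respect to local embeddings of $Y$. In particular, this holds for the potentials of K\"ahler-Einstein metrics on compact klt K\"ahler pairs.
\end{corollary}

The last assertion answers the H\"older continuity conjecture of Guedj, Guenancia and Zeriahi \cite{GGZ}. Continuity is due in general to Cho and Choi \cite{CC}, and H\"older continuity on the regular part to \cite{DD}. The closest earlier result is that of Guo, Ko\l odziej, Song and Sturm \cite{GKSS}, for smoothable projective varieties under a Ricci lower bound. A version under an RCD hypothesis is announced in \cite{GSS}.

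Theorem \ref{A} uses (\ref{semi}) and (\ref{js}), which at present appear in preprints. Theorem \ref{B} and Corollary \ref{C} do not depend on those papers.

\vspace{0.1in}

Section 2 contains the plan and the estimates common to both flows. Theorem \ref{A} is proved in Section 3, and Theorem \ref{B} and Corollary \ref{C} in Section 4. Section 5 lists what remains open.

\vspace{0.1in}

\noindent{\bf Notations:} $c$ and $C$ are positive constants which may change from line to line. We write $\Box=\p_t-\Delta$ for the heat operator of the evolving metric. Chern classes are normalized so that $[\Ric]=c_1$.

\section{The Plan and Basic Estimates}

We take the following facts about (\ref{gkrf}) from \cite[Sections 2 and 4]{Z}:
\begin{gather}
u\le C,\qquad\dot u\le C,\qquad\p_t(\dot u+u)\le C,\label{basic}\\
C^{-1}e^{C\dot u}\omega_0\le\tw(t)\le Ce^{-C\dot u}\omega_0,\label{metric}\\
\Box\bigl((1-e^{t-T'})\dot u+u\bigr)=-n+{\rm tr}_{\tw}\,\omega_{T'}\quad\text{for every }T'\in\mathbb R.\label{evol}
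\end{gather}

For (\ref{krf}) we have $\p_t(\dot u+u)=-R-n$, so Theorem \ref{A} comes down to the lower bound for $R$. We show that if $(T-t)R$ is small at one point, then a power of $K_X$ is topologically trivial on a large ball around it, at the scale $\sqrt{T-t}$. Such a ball cannot contain a positive dimensional fibre of $f$.

For Theorem \ref{B}, we extract from the flow a stability property of $u(T)$, of the kind introduced by Ko\l odziej. Section 4 shows that on a space of klt type this property alone forces H\"older continuity.

\vspace{0.1in}

Let $\pi:M\to Y$ be a surjective holomorphic map with connected fibres from a closed K\"ahler manifold onto a normal K\"ahler space. Bounded $\pi^*\omega_Y$-psh functions are constant on the fibres, and are exactly the pullbacks of bounded $\omega_Y$-psh functions. We identify the two.

\begin{definition}
A bounded $\omega_Y$-psh function $\phi$ is \emph{stable} if there is $\kappa\in(0,1]$ such that, for every $K$ and every $\omega_Y$-psh function $\psi$ with $|\psi|\le K$,
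$$\sup(\psi-\phi)\le C_K\|(\psi-\phi)_+\|_{L^1(M)}^\kappa .$$
\end{definition}

This does not depend on $M$. Indeed, given two such maps, let $Z\subset Y$ be a proper analytic subset outside which $Y$ is smooth and both maps are submersions. By \L ojasiewicz's inequality for the Jacobians, the direct images of both volume forms lie between $c\,\omega_Y^{\dim Y}$ and $C\,{\rm dist}(\cdot,Z)^{-C}\omega_Y^{\dim Y}$. Both give mass at most $Cr^c$ to the $r$-neighbourhood of $Z$. So on uniformly bounded functions, each $L^1$ norm is controlled by a power of the other.

Write $\omega_t=\lambda\omega_0+(1-\lambda)\omega_T$, where $\lambda(t)=\frac{e^{-t}-e^{-T}}{1-e^{-T}}$ is comparable to $T-t$. Under (\ref{semi}), fix a smooth $\varphi_0$ with $\omega_T+\ddb\varphi_0=f^*\omega_Y$. The use of an auxiliary Monge-Amp\`ere equation below is in the spirit of \cite{GPT}.

\begin{prop}\label{stab}
Assume (\ref{semi}) for the flow (\ref{gkrf}). Then $u$ is uniformly bounded. If $\psi$ is $\omega_T$-psh, $|\psi|\le K$ and $a=\lambda(s)\in(0,\frac12]$, then
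\begin{equation}\label{comp}
\sup_X(\psi-u(T))\le C_K\,a|\log a|+C_K\,a^{-n}\|(\psi-u(s))_+\|_{L^2(X)} .
\end{equation}
Consequently $u(T)-\varphi_0$ is stable.
\end{prop}

\begin{proof}
If a bounded quasi-psh function $w$ satisfies $\ddb w\ge\beta$ with $\beta$ smooth, then $\beta\le0$ at any maximum point of $w$. One sees this by restricting to complex lines.

Let $m(t)=\max_X((1-\lambda)\psi-u(t))$, a locally Lipschitz function. At a maximum point $\tw(t)\ge\lambda\omega_0$, and so $\dot u\ge n\log\lambda-C$ there. Hence
\begin{equation}\label{m}
m'(t)\le C_K-n\log\lambda(t)\quad\text{for almost every }t .
\end{equation}
Taking $\psi=\varphi_0$ gives the known lower bound for $u$.

Now let $J>\|(\psi-u(s))_+\|_{L^2}$. As $\psi$ is upper semicontinuous, there is a smooth $G\ge\max(1,(\psi-u(s))/J)$ with $\|G\|_{L^2}\le C$. By Yau's theorem we can solve $(\omega_0+\ddb\rho)^n=bG\Omega$ with $\sup\rho=0$, where the constant $b$ lies in $[C^{-1},C]$. By \cite{Ko}, $|\rho|\le C$. At a maximum point of $(1-a)\psi+a\rho-u(s)$ we have $\tw(s)\ge a(\omega_0+\ddb\rho)$. Since $\tw(s)^n\le C\Omega$, we get $G\le Ca^{-n}$ there. Thus $m(s)\le Ca^{-n}J+C_Ka$, and integrating (\ref{m}) over $[s,T)$ proves (\ref{comp}).

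Finally, $u(s)\ge u(T)-Ca$ by (\ref{basic}). Applying (\ref{comp}) to $\psi-Ca$ gives
$$\sup(\psi-u(T))\le C_K(a^{1/2}+a^{-n}I^{1/2}),\qquad I=\|(\psi-u(T))_+\|_{L^1}.$$
For small $I>0$ take $a=I^{1/(2n+1)}$, and for $I=0$ let $a\to0$. For $I$ bounded away from $0$ there is nothing to prove.
\end{proof}

\section{The K\"ahler-Ricci Flow Case}

\subsection{Small scalar curvature and the canonical bundle}

In this subsection we use the unnormalized flow $\p_t\omega=-\Ric(\omega)$, for which $\Box R=|\Ric|^2$. Let $d\nu_{x,t}=H(x,0;\cdot,t)\,dV_t$, $t<0$, be the conjugate heat kernel measures based at $(x,0)$. They are probability measures, and $\frac d{dt}\int v\,d\nu_{x,t}=\int\Box v\,d\nu_{x,t}$.

\begin{prop}\label{gap}
Let $\omega_i(t)$, $t\in[-T_i,0]$, be K\"ahler-Ricci flows on $X$ with $T_i\to\infty$. Assume that Perelman's entropy satisfies $\nu[\omega_i(-T_i),2T_i]\ge-A$, and that
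$$-\e_i\le R\le A,\qquad R(x_i,0)\le\e_i,\qquad\e_i\to0 .$$
Then for large $i$, some $K_X^{-m}$ with $m\ge1$ has a smooth section without zeros on the time $0$ ball $B_0(x_i,A)$.
\end{prop}

Let $r_\Rm(y)$ be the supremum of those $r\le1$ for which $|\Rm|\le r^{-2}$ on $B(y,r)$. It is $1$-Lipschitz. The following known estimates hold for $t\in[-2,-1]$, with constants independent of $i$.
\begin{itemize}
\item[(E1)] Balls of radius $r\le1$ have volume between $cr^{2n}$ and $Cr^{2n}$ \cite{P,QZ2}. So a ball of radius $\Lambda\ge1$ is covered by $e^{C\Lambda}$ unit balls.
\item[(E2)] $ce^{-Cd_t(x,y)^2}\le H(x,0;y,t)\le Ce^{-cd_t(x,y)^2}$ \cite{BZ}.
\item[(E3)] The part of a unit ball where $r_\Rm<\delta$ has volume at most $C\delta^3$, by the $L^p$ bound for $r_\Rm^{-1}$, $p<4$, in \cite{Ba}.
\item[(E4)] $|\nabla\Rm|\le C(\delta)$ where $r_\Rm\ge\delta$, by backward pseudolocality \cite{BZ} and Shi's estimates.
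\end{itemize}
We also use the Harnack inequality of Q. Zhang \cite{QZ1}. For $t<0$ and $0\le v\le1$,
\begin{equation}\label{harn}
\int v\,d\nu_{x',t}\le e^{Cd_0(x,x')^2/|t|}\Bigl(\int v\,d\nu_{x,t}\Bigr)^{1/2}.
\end{equation}
The idea in Step 2 of removing holonomy by passing to a power, and then cutting off the singular region, comes from Donaldson and Sun \cite{DS}.

\begin{proof}[Proof of Proposition \ref{gap}]
We drop the index $i$. Throughout, $x'$ is any point of $B_0(x,A)$, and $o(1)$ tends to $0$ as $i\to\infty$, uniformly in $x'$.

\emph{Step 1: the Ricci curvature is small on average.} From $\Box R=|\Ric|^2$,
\begin{equation}\label{ric2}
\int_{-2}^0\!\int|\Ric|^2d\nu_{x,t}\,dt\le2\e_i,\qquad\int_{-2}^0\!\int|\Ric|^2d\nu_{x',t}\,dt\le C .
\end{equation}
We claim that
\begin{equation}\label{ric1}
\int_{-2}^0\!\int|\Ric|\,d\nu_{x',t}\,dt=o(1).
\end{equation}
Fix a small $\tau>0$. By the second bound in (\ref{ric2}), the times $t>-\tau$ contribute at most $C\sqrt\tau$, and the set $\{|\Ric|>1/\tau\}$ at most $C\tau$. The rest is $o(1)$, by (\ref{harn}) for $v=\min(\tau|\Ric|,1)$ and the first bound in (\ref{ric2}). As $\tau$ is arbitrary, the claim follows.

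\emph{Step 2: an almost parallel section.} Choose $s\in[-2,-1]$ with $\int|\Ric|^2d\nu_{x,s}\le2\e_i$, and work at time $s$. Let $D$ denote the Chern connection. We construct $m$ and a smooth section $\sigma$ of $K_X^{-m}$ such that, for large $i$,
\begin{equation}\label{sec}
|\sigma|\le1,\qquad m+|D\sigma|\le C,\qquad\int(1-|\sigma|^2+|D\sigma|^2)\,d\nu_{x',s}\le\tfrac1{10}.
\end{equation}

Fix $\Lambda$ large and $\delta,\eta$ small, and put $W=B(x,\Lambda+1)\cap\{r_\Rm\ge\delta\}$. By (E1), (E4) and the lower bound in (E2), $|\Ric|=o(1)$ uniformly on the $\delta/2$-neighbourhood of $W$. By (E1), the injectivity radius is bounded below there. So we can cover $W$ by at most $C(\Lambda,\delta)$ strongly convex balls $B_j$ contained in that neighbourhood. We can also choose $\xi_j\ge0$ supported in $B_j$, with $|d\xi_j|\le C(\Lambda,\delta)$ and $\sum\xi_j=1$ near $W$.

The curvature of $K_X^{-1}$ is $\Ric$. Radial parallel transport therefore gives unit sections $\sigma_j$ over $B_j$ with $|D\sigma_j|=o(1)$. Each nonempty $B_j\cap B_l$ is convex, so on it $\sigma_j/\sigma_l=\zeta_{jl}+o(1)$ for a constant $\zeta_{jl}$ of modulus one. By Dirichlet's approximation theorem, there is $1\le m\le C(\Lambda,\delta,\eta)$ with $|\zeta_{jl}^m-1|\le\eta$ for all $j,l$. Then $\sigma'=\sum\xi_j\sigma_j^m$ satisfies, on $W$,
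$$|\sigma'|\le1,\qquad 1-|\sigma'|+|D\sigma'|\le C(\Lambda,\delta)\eta+o(1).$$

Let $\sigma$ be the product of $\sigma'$ with two Lipschitz cutoffs. One goes from $1$ to $0$ as $d_s(x,\cdot)$ goes from $\Lambda$ to $\Lambda+1$. The other does so as $r_\Rm$ goes from $2\delta$ down to $\delta$. By (E2) and (E3), the integral in (\ref{sec}) is at most
$$C\nu_{x',s}\bigl(X\setminus B(x,\Lambda)\bigr)+C(\Lambda)\delta^{-2}\delta^3+C(\Lambda,\delta)\eta+o(1).$$
The first term tends to $0$ as $\Lambda\to\infty$, uniformly in $i$ and $x'$, by (E1), (E2) and (\ref{harn}). Choose $\Lambda$, then $\delta$, then $\eta$, and finally smooth $\sigma$. This gives (\ref{sec}).

\emph{Step 3: evolving the section.} Solve $\p_t\sigma=g^{j\bar k}\nabla_j\nabla_{\bar k}\sigma$ on $[s,0]$. The metric $h=(\det g)^m$ of $K_X^{-m}$ satisfies $\p_t\log h=-mR$, and $[\nabla_j,\nabla_{\bar k}]\sigma=mR_{j\bar k}\sigma$. The resulting scalar curvature terms cancel, and
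\begin{equation}\label{boch}
\Box|\sigma|^2=-|D\sigma|^2 .
\end{equation}
In a unitary frame,
\begin{align*}
\p_t\nabla_{\bar l}\sigma&=\nabla_{\bar l}\nabla_j\nabla_{\bar j}\sigma=\nabla_j\nabla_{\bar j}\nabla_{\bar l}\sigma+\Ric*D\sigma,\\
\p_t\nabla_l\sigma&=\nabla_l(\nabla_{\bar j}\nabla_j\sigma+mR\sigma)-m(\p_lR)\sigma=\nabla_{\bar j}\nabla_j\nabla_l\sigma+\Ric*D\sigma .
\end{align*}
No derivative of $R$ survives, so
\begin{equation}\label{boch2}
\Box|D\sigma|^2\le-|D^2\sigma|^2+C|\Ric||D\sigma|^2 .
\end{equation}
By Kato's inequality, $v=(1+|D\sigma|^2)^{1/2}$ satisfies $\Box v\le C|\Ric|v$. On the other hand, $1\le R+2\le A+2$. So for a large constant $b$, the function $w=e^{bt}(R+2)$ satisfies
$$\Box w=e^{bt}\bigl(|\Ric|^2+b(R+2)\bigr)\ge C|\Ric|w .$$
The maximum principle for $v/w$ gives $|D\sigma|\le C$ on $X\times[s,0]$.

Now put $E(t)=\int|D\sigma|^2d\nu_{x',t}$. By (\ref{boch2}) and (\ref{ric1}), $E(t)\le E(s)+o(1)$. By (\ref{boch}) and (\ref{sec}),
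$$|\sigma|^2(x',0)=\int|\sigma|^2d\nu_{x',s}-\int_s^0E(t)\,dt\ge\tfrac45-o(1)>0 .\qedhere$$
\end{proof}

\subsection{The proof of Theorem \ref{A}}

We first claim that there are $c>0$ and $t_0<T$ with
\begin{equation}\label{low}
R(x,t)\ge\frac c{T-t}\quad\text{whenever }t\ge t_0\text{ and }{\rm dist}_{\tw(t)}(x,\N)\le\sqrt{T-t}.
\end{equation}
Otherwise there are such points $(x_i,t_i)$ with $t_i\to T$ and $\limsup\,(T-t_i)R(x_i,t_i)\le0$. The metrics $e^t\tw(t)$ solve the unnormalized flow in the time variable $e^t-1$. Rescale that flow parabolically by $(T-t_i)^{-1}$, and shift time so that $t_i$ corresponds to $0$. The hypotheses of Proposition \ref{gap} hold for all large $A$, by (\ref{js}), the bound $R\ge-C$, and the scale invariance of the entropy.

By (\ref{semi}), $f$ lowers the dimension of each subvariety in the definition of $\N$. So every point of $\N$ lies on a fibre of positive dimension. By (\ref{js}), for a fixed large $A$ the ball $B_0(x_i,A)$ contains such a fibre. Let $V$ be one of its irreducible components. Since $[\omega_T]|_V=0$, the class $c_1(X)|_V$ is a positive multiple of $[\omega_0]|_V$, and $\int_Vc_1(X)^{\dim V}>0$. But Proposition \ref{gap} makes a power of $K_X$ trivial near $V$. This contradiction proves (\ref{low}), and with it the last assertion of the theorem.

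Since $u$ is bounded,
\begin{equation}\label{int}
-\dot u(x,t)=\int_0^tR(x,s)\,ds+O(1).
\end{equation}
By (\ref{js}), $-\dot u\le C\log^+\frac1{T-t}+C$. Then (\ref{metric}) gives $\tw(t)\le C(T-t)^{-C}\omega_0$. After increasing $t_0$, there is thus $N\ge1$ such that (\ref{low}) applies at $(x,s)$ whenever $s\ge t_0$ and $T-s\ge d_\N(x)^{1/N}$. At the other times we use $R\ge-C$. From (\ref{int}),
$$-\dot u\ge c\log^+\frac1{\max(T-t,\,d_\N^{1/N})}-C\ge\frac cN\,\Theta-C .$$

The upper bound for $-\dot u$ is already proved if $\N=X$. Otherwise, by \cite{CT}, there is a function $\rho$ with analytic singularities exactly along $\N$ such that $\omega_T+\ddb\rho\ge c\,\omega_0$. By \L ojasiewicz's inequality, $\rho\ge-C\log^+(1/d_\N)-C$. Take $T'>T$ so close to $T$ that $\omega_{T'}+\ddb\rho\ge0$. As in \cite{CT}, (\ref{evol}) and the minimum principle give $(1-e^{t-T'})\dot u+u-\rho\ge-C$. Hence $-\dot u\le C\log^+(1/d_\N)+C$. Together with the previous upper bound, this gives $-\dot u\le C\Theta+C$.

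Finally, $(u(t)-u(T))/(T-t)$ is the average of $-\dot u$ over $[t,T)$. For $s$ in this interval,
$$\Theta(x,t)\le\Theta(x,s)\le\Theta(x,t)+\log\frac{T-t}{T-s},$$
and the last term has average $1$. Theorem \ref{A} follows.

\section{Applications to Semi-ample Classes}

\begin{definition}\label{klt}
A compact connected normal K\"ahler space $(Y,\omega_Y)$ is \emph{of klt type} if there are a closed K\"ahler manifold $M$, a projective surjection $\pi:M\to Y$ with connected fibres, and a $\mathbb Q$-divisor $E=\sum e_lE_l$ with simple normal crossing support, such that:
\begin{itemize}
\item $e_l>-1$ for all $l$, and ${\rm codim}\,\pi(E_l)\ge2$ whenever $e_l>0$;
\item $c_1(M)+c_1(E)+A\pi^*[\omega_Y]$ is a K\"ahler class for some $A>0$.
\end{itemize}
\end{definition}

If $(Y,\Delta)$ is klt, take a log resolution with an effective exceptional divisor $E'$ such that $-E'$ is $\pi$-ample, and put $E=K_M-\pi^*(K_Y+\Delta)-\e E'$ with $\e>0$ small and rational. If $Y$ arises from (\ref{krf}), take $\pi=f$ and $E=0$; here $-K_X$ is $f$-ample.

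\begin{theorem}\label{H}
On a space of klt type, every stable function is H\"older continuous.
\end{theorem}

We may assume $\dim Y>0$. Fix a stable $\phi$, and write $\chi=\pi^*\omega_Y$ and $M_y=\pi^{-1}(y)$. Let $s_l$ be the defining sections of the $E_l$. We can choose a K\"ahler form $\omega$ and a smooth volume form $dV$ on $M$ so that the \emph{finite} measure $\mu=\prod|s_l|^{2e_l}dV$ satisfies
\begin{equation}\label{mu}
\Ric(\mu)=2\omega-A\chi\quad\text{off the support of }E .
\end{equation}

As in \cite{DD}, we apply stability to a Kiselman-Legendre transform of $\phi$. The difficulty is that this transform is not $\chi$-psh, because it varies along the fibres of $\pi$. We control that variation by a Harnack inequality, and then return to $Y$ by means of Bergman kernels.

\subsection{Uniformity in families}

We call a set or function \emph{definable} if it is globally subanalytic. This class is closed under first order definitions, in particular under suprema and infima \cite{DM}. Embed $M$ real analytically in a Euclidean space. Let $d$ be the restriction of the Euclidean distance, with closed balls $B(x,r)$. A function on $Y$ is called definable if its pullback is. The letters $h,h_1,\dots$ denote definable functions with values in $(0,1]$, not necessarily continuous. We need three facts.

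\begin{itemize}
\item[(D1)] If $H>0$ is definable on $Z\times(0,1]$ and nondecreasing in the second variable, then $H(z,r)\ge h(z)r^N$ for some $h$ and some integer $N\ge1$.

Indeed, $H(z,r)$ is asymptotic to a multiple of a power of $r$ as $r\to0$, and only finitely many exponents occur \cite[5.2]{DM}. Take $N$ above them all, and $h=\min(1,\inf_rr^{-N}H)$.

\item[(D2)] If $H\ge0$ is definable on $Z\times\mathbb R^k$, then the set of $z$ with $\int H(z,\cdot)<\infty$ is definable, and on it the integral is bounded by a definable function.

This follows from \cite{CLR}, applied to the subgraphs. It is shown there that this set is definable, and that the integral is a polynomial in definable functions and their logarithms.

\item[(D3)] Let $F_z\subset M$ be a definable family of nonempty compact sets. Let $h_1$ be given on $M$, and let $K\ge1$ be an integer. Then there are $N$ and $h$ as follows. For all $x'\in F_z$ and $r\in(0,1]$, there are $x\in F_z$ and $\rho$ with
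$$h(z)r^N\le\rho\le\min(r,h_1(x)),\qquad d(x,x')<\rho^K .$$

To see this, let $H(z,r)$ be the infimum over $x'\in F_z$ of the supremum of those $\rho$ for which some $x\in F_z$ has $\rho\le\min(r,h_1(x))$ and $d(x,x')<\rho^K$. Finitely many of the open balls with centre $x$ and radius $\min(r,h_1(x))^K$ cover $F_z$. So $H>0$, and (D1) applies to $H/2$.
\end{itemize}

\subsection{Regularization}

Let $a>0$ be small and put $\delta=a^{2/\kappa}$, where $\kappa$ is the stability exponent. \emph{No constant or definable function below depends on $a$.} Set
$$P(x,r)=\sup_{B(x,r)}\phi,\qquad L(x)=\inf_{0<r\le\delta}\Bigl(\frac{P(x,r)-\phi(x)}a+|\log r|\Bigr).$$
For each $a$ the function $L$ is bounded, and $L\ge|\log\delta|$.

Cover $M$ by finitely many charts, each relatively compact in a larger chart where $\chi=\ddb v_i$. Let $P_i(x,r)+v_i(x)$ be the supremum of $\phi+v_i$ over the coordinate ball of centre $x$ and radius $r$. Then $P_i$ is convex and nondecreasing in $\log r$, and tends to $\phi(x)$ as $r\to0$. For small $r$,
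\begin{equation}\label{chart}
P(x,r/C_*)-C_*r\le P_i(x,r)\le P(x,C_*r)+C_*r .
\end{equation}
Suppose that $d(x,x')\le s$, that $P(x,r)\le\phi(x)+\beta$, and that $r/s\ge16C_*^4$. By (\ref{chart}), $P_i(x',\cdot)$ increases by at most $\beta+r$ between the radii $2C_*s$ and $r/(2C_*)$. By convexity,
\begin{equation}\label{slope}
\frac{\p P_i(x',\tau)}{\p\log\tau}\le\frac{2(\beta+r)}{\log(r/s)}\quad\text{for almost all }\tau\le2C_*s .
\end{equation}

Also, the supremum of a bounded psh function on a ball of radius $r$ exceeds its mean on the concentric ball of radius $\sqrt r$ by at most $C\sqrt r$. That mean differs from the function by $O(r)$ in $L^1$. Therefore
\begin{equation}\label{L1}
\|P(\cdot,r)-\phi\|_{L^1(M)}\le C\sqrt r .
\end{equation}

\begin{lemma}\label{reg}
There is a function $\phi_a$ with $|\phi_a-\phi-aL|\le Ca$ and $\chi+\ddb\phi_a\ge-C_0a\omega$. Moreover:
\begin{itemize}
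\item[(a)] $P(x,e^{-2L(x)})\le\phi(x)+2aL(x)$;
\item[(b)] $L(x')\le5L(x)$ if $\pi(x')=\pi(x)$ and $d(x,x')\le e^{-3L(x)}$;
\item[(c)] $\phi_a(x')\ge\phi(x)+aL(x)-Ca$ if $d(x,x')\le e^{-8L(x)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By Kiselman's minimum principle \cite{Ki}, $\Lambda_i=\inf_{r\le\delta}(P_i(\cdot,r)-a\log r)$ is $\chi$-psh on the $i$-th chart. By (\ref{chart}), $|\Lambda_i-\phi-aL|\le Ca$. Choose smooth $\tau_i$ with values in $[-1,0]$, equal to $-1$ near the boundary of the chart, whose zero sets cover $M$. Then $\phi_a=\max_i(\Lambda_i+3Ca\tau_i)$ has the first two properties, since no chart contributes near its boundary.

For (a), choose $r$ for which the expression defining $L(x)$ is at most $2L(x)$. Then $r\ge e^{-2L(x)}$. For (b), test $L(x')$ with $r=e^{-3L(x)}$ and use (a).

For (c), apply (\ref{slope}) with $r=e^{-2L(x)}$, $s=e^{-8L(x)}$ and $\beta=2aL(x)$. The slope is at most $a$, so the infimum defining $\Lambda_i(x')$ may be taken over radii $\tau\ge2C_*s$. For these, $P_i(x',\tau)\ge P(x,\tau/(2C_*))-Ca$, which gives (c).
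\end{proof}

\subsection{A Harnack inequality on the fibres}

The result of this subsection is an analogue, at a finite scale, of Izumi's inequality for vanishing orders. We begin with a Remez type inequality on curves.

Let $\Gamma\subset\mathbb P^k$ be an irreducible curve of degree at most $D$, and let $p$ be a ratio of two coordinates which is nonconstant on $\Gamma$. Regard $p$ as a map to $\mathbb P^1$ defined on the closure $\Gamma'$ of its graph. We call $\Gamma$ \emph{$\e$-regular} if, for some such $p$, there is a nonempty set $\Sigma\subset\mathbb P^1$ of at most $D'$ points, pairwise at distance at least $\e$, such that $\Gamma'\setminus p^{-1}(\Sigma)$ is smooth and on it
\begin{equation}\label{good}
\omega_{FS}\le\e^{-2}\,{\rm dist}(p,\Sigma)^{2/D-2}\,p^*\omega_{\mathbb P^1}.
\end{equation}
In particular, $p$ is an unramified covering of degree at most $D$ over $\mathbb P^1\setminus\Sigma$. For a suitable $D'=D'(D)$, every $\Gamma$ is $\e$-regular for all small $\e$: put into $\Sigma$ the images of the singular points and of the ramification points, whose orders are at most $D$. The condition is semialgebraic in $\e$ and the Chow point of $\Gamma$.

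\begin{lemma}\label{remez}
Let $\Gamma$ be $\e$-regular, and let $v$ be a bounded $\omega_{FS}$-subharmonic function on $\Gamma$. For $x\in\Gamma$ and $0<r\le\e\le\frac12$,
$$\sup_\Gamma v\le\sup_{\Gamma\cap B_{FS}(x,r)}v+C(D,k)\,|\log r| .$$
\end{lemma}

\begin{proof}
We work on the normalization $\widetilde\Gamma$. By a \emph{disc} we mean a lift of a round disc in $\mathbb P^1$ whose radius is at most half the distance from its centre to $\Sigma$. Means are taken with respect to $p^*\omega_{\mathbb P^1}$.

First we show that the mean oscillation of $v$ on any disc is at most $C$. By approximation we may assume $v$ smooth. For $b\in\mathbb R$ and $t>0$, the function $w=\min((v-b)_+,t)$ satisfies
$$\int_{\widetilde\Gamma}\sqrt{-1}\,\p w\wedge\bar\p w=-\int_{\widetilde\Gamma}w\,\ddb v\le t\int_{\widetilde\Gamma}\omega_{FS}\le Ct .$$
Let $b_0$ be a median of $v$ on the disc, and take $b=b_0+t$. Then $w$ vanishes on half of the disc. By the Poincar\'e-Sobolev inequality, the mean of $w^4$ is at most $Ct^2$. So $\{v>b_0+2t\}$ has relative measure at most $Ct^{-2}$. The same holds for $\{v<b_0-2t\}$, using $t-w$ with $b=b_0-2t$. Integration in $t$ gives the assertion.

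Put $\rho=(r/C')^{2D}$ with $C'$ large, and $\Gamma_\rho=\{{\rm dist}(p,\Sigma)\ge\rho\}$. This set is obtained from $\widetilde\Gamma$ by removing topological discs with disjoint closures, so it is connected. For $\xi\in\Gamma_\rho$, let $m(\xi)$ be the mean of $v$ on the disc of radius $\rho/10$ centred at $\xi$. By (\ref{good}), these small discs and the removed pieces have $\omega_{FS}$-diameter at most $C\e^{-1}\rho^{1/D}\le r/10$. So $\omega_{FS}$ has a uniformly bounded potential on each of them. The mean value inequality and the maximum principle give $\sup v\le\sup m+C$. Also, one of the small discs lies in $B_{FS}(x,r)$, so $\inf m\le\sup_{\Gamma\cap B_{FS}(x,r)}v$.

It remains to bound the oscillation of $m$. The set $\Gamma_\rho$ is covered by $O(|\log\rho|)$ discs, each of radius one tenth of the distance from its centre to $\Sigma$. Two of these which meet lie in a common disc of comparable size, so their means differ by at most $C$. Each small disc is compared with one of them by $O(|\log\rho|)$ doublings. As $\Gamma_\rho$ is connected, $\sup m-\inf m\le C|\log\rho|\le C|\log r|$.
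\end{proof}

Let $\overline L(y)$ and $\underline L(y)$ be the supremum and the infimum of $L$ on $M_y$.

\begin{prop}\label{fib}
There are $C_1$ and $h$ such that $\overline L\le C_1(\underline L+|\log h|)$ on $Y$.
\end{prop}

\begin{proof}
The statement is local on $Y$. Since $\pi$ is projective, we may assume that the fibres lie in a fixed $\mathbb P^k$ and are cut out by equations of bounded degree. On them, $\omega$ and $d$ are uniformly comparable to the Fubini-Study form and distance.

The number and the degrees of the components of $M_y$ are bounded. Any two points of a component lie on a linear section of dimension one, and this section is connected \cite[Section 3.3]{La}. So there is $D$ such that any two points $x,x'$ of a fibre are joined within it by a chain of at most $D$ irreducible curves of degree at most $D$ (the empty chain if $x=x'$). Let $\e(x,x')$ be half the supremum of those $\e\le1$ for which the curves can all be chosen $\e$-regular. This is a positive definable function.

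On $M_y$, the function $(\phi_a-\phi(y))/a=L+O(1)$ is $C\omega_{FS}$-psh. Let $\Gamma\subset M_y$ be $\e$-regular and $x\in\Gamma$. Lemma \ref{reg}(b) and Lemma \ref{remez}, with $r=c\,\e e^{-3L(x)}$, give $\sup_\Gamma L\le C(L(x)+|\log\e|)$. Going along the chain,
\begin{equation}\label{chain}
L(x')\le C\bigl(L(x)+|\log\e(x,x')|\bigr).
\end{equation}

Next we remove the dependence of the last term on $x$. The function
$$H(x',r)=\inf_{x\in M_y}\ \sup_{x_1\in M_y\cap B(x,r)}\e(x_1,x'),\qquad y=\pi(x'),$$
is positive, since $M_y$ has a finite $r$-net. By (D1), $H\ge h_1(x')r^N$. Given $x$, take $r=e^{-3L(x)}$ and $x_1\in M_y\cap B(x,r)$ with $\e(x_1,x')\ge H/2$. Then $L(x_1)\le5L(x)$. Applying (\ref{chain}) to $(x_1,x')$ and minimizing over $x$, we get
$$L(x')\le C_2\bigl(\underline L(y)+|\log h_1(x')|\bigr)\quad\text{for all }x'\in M_y .$$

Finally, apply (D3) to the fibres, with $K\ge6C_2$ and $r=e^{-\underline L(y)}$. For each $x'\in M_y$ we get $x\in M_y$ and $\rho\ge h(y)r^{N'}$ with $L(x)\le2C_2|\log\rho|$ and $d(x,x')<\rho^K\le e^{-3L(x)}$. By Lemma \ref{reg}(b),
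$$L(x')\le10C_2\bigl(N'\underline L(y)+|\log h(y)|\bigr).\qedhere$$
\end{proof}

\subsection{The proof of Theorem \ref{H}}

Cover $Y$ by finitely many sets $U_j'\Subset U_j$, cut out by concentric balls of diameter at most $1$ in local embeddings $z=z_j$. We may assume that $\omega_Y=\ddb g_j$ near $\overline U_j$. The manifolds $M_j=\pi^{-1}(U_j)$ are weakly pseudoconvex. Put
$$k=\frac1{C_0a},\qquad w_j=k(g_j+\phi_a),\qquad\|F\|_j^2=\int_{M_j}|F|^2e^{-w_j}d\mu .$$
Then $\ddb w_j\ge-\omega$. For $y\in\overline{U_j'}$ and $r$ at most a small fixed $r_0$, let $U_j(y,r)=\{|z-z(y)|<r\}\subset U_j$. Since $\mu(B(x,r))\ge cr^C$ uniformly, there is $Q$ such that $|z-z(y)|^{-Q}$ is not $\mu$-integrable near $M_y$, for any $y$.

\begin{lemma}\label{ext}
Let $0<\e\le1$ and $0\le q\le Q+1$, and suppose that $|z-z(y)|^{-q}$ is not $\mu$-integrable near $M_y$. For every holomorphic $G$ on $U_j(y,r)$, there is a holomorphic $F$ on $U_j$ with $F(y)=G(y)$ and
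$$\|F\|_j^2\le C\e^{-1}r^{-q-2\e}\int_{\pi^{-1}U_j(y,r)}|G|^2e^{-w_j}d\mu .$$
\end{lemma}

\begin{proof}
Assume $z(y)=0$, and let $W=w_j+q\log|z|+\e\log(|z|^2+r^2)+C|z|^2$. View $e^{-W}\mu$ as a singular metric on the line bundle $-K_M+\lceil E\rceil$. By (\ref{mu}), and since $\lceil E\rceil-E$ is effective, its curvature current dominates the K\"ahler form
$$\omega'=\omega+\e\,\ddb\log(|z|^2+r^2).$$
Let $\xi$ be a cutoff function of $|z|/r$, equal to $1$ for $|z|\le r/2$ and supported in $|z|<r$. Then $|\bar\p\xi|^2_{\omega'}\le C/\e$. The H\"ormander-Demailly theorem \cite{D1} gives a solution of $\bar\p\beta=G\bar\p\xi$, with values in $\mathcal O(\lceil E\rceil)$, such that
$$\int_{M_j}|\beta|^2e^{-W}d\mu\le\frac C\e\int_{r/2<|z|<r}|G|^2e^{-W}d\mu .$$
The function $F=\xi G-\beta$ is meromorphic, with poles only on those $E_l$ for which $e_l>0$. So it descends to a holomorphic function outside a set of codimension two in $U_j$, and it extends by normality. Near $y$ we have $\beta=G-F$, and the finiteness of the left side forces $F(y)=G(y)$. The estimate follows since $W\le w_j+C$.
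\end{proof}

Define the Bergman densities
$$b_j(y)=e^{-kg_j(y)}\sup\{|F(y)|^2:F\in\mathcal O(U_j),\ \|F\|_j\le1\}.$$
The functions $k^{-1}\log b_j$ are $\chi$-psh on $M_j$. Testing with a constant shows that they are bounded below independently of $a$.

\vspace{0.1in}

\emph{Step 1: upper bound.} We claim that
\begin{equation}\label{up}
\log b_j\le k\phi+C|\log a|\quad\text{on }U_j' .
\end{equation}
For $x\in\pi^{-1}(U_j')$ and $F$ holomorphic, $|F(x)|^2\le C\delta^{-C}\int_{B(x,\delta)}|F|^2d\mu$. To see this, take a polydisc centred at $x$, of radii comparable to $\delta$, whose distinguished boundary stays at distance $c\delta$ from the support of $E$. Then use the maximum principle and the mean value inequality. On $B(x,\delta)$ we have $\phi_a\le P(x,2\delta)+Ca|\log a|$, and $kg_j$ oscillates by at most $C$. Hence
\begin{equation}\label{up0}
k^{-1}\log b_j\le P(\cdot,2\delta)+Ca|\log a| .
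\end{equation}

We now glue these functions, following Demailly \cite{D2}. Let $y\in U_j'\cap U_l'$. If $r_0$ is small, then $U_l(y,r_0)\subset U_j$, and on this set $g_j-g_l={\rm Re}\,\Phi$ with $\Phi$ holomorphic. For $F\in\mathcal O(U_j)$, apply Lemma \ref{ext} on $U_l$ to $G=Fe^{-k\Phi/2}$, with $q=Q$, $\e=1$ and $r=r_0$. This gives $b_j(y)\le Cb_l(y)$.

So we can take a maximum as in Lemma \ref{reg}, this time with cutoff functions on $Y$. We obtain a uniformly bounded $(1+Ca)\chi$-psh function within $Ca$ of $k^{-1}\log b_j$ on each $U_j'$. Dividing it by $1+Ca$ gives a $\chi$-psh function $\psi$ with the same two bounds. By (\ref{up0}) and (\ref{L1}),
$$\|(\psi-Ca|\log a|-\phi)_+\|_{L^1(M)}\le C\sqrt\delta .$$
Since $\delta^{\kappa/2}=a$, stability gives $\psi\le\phi+Ca|\log a|$. This proves (\ref{up}).

\vspace{0.1in}

\emph{Step 2: lower bound.} By (D1), there are $N$ and $h_2$ with the following property. For $y\in U_j'$ and $s\in(0,1]$, the radius $r=h_2(y)s^N$ is at most $\min(r_0,s)$, and $\pi^{-1}U_j(y,r)$ lies within distance $s$ of $M_y$. Take $s=e^{-8\overline L(y)}$. By Lemma \ref{reg}(c), and since $kr\le C$,
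\begin{equation}\label{w}
w_j\ge kg_j(y)+k\phi(y)+\underline L(y)/C_0-C\quad\text{on }\pi^{-1}U_j(y,r).
\end{equation}

Fix a rational $\e\in(0,1]$ with $48NC_0C_1\e\le1$. Let $q(y)$ be the largest number in $\{0,\e,2\e,\dots\}$ for which $\int_{M_j}|z-z(y)|^{-q(y)}d\mu$ is finite. It exists because $\mu$ is finite; this is where the klt condition is essential. The measure $\mu$ is comparable to one with definable density, and $q(y)<Q$. So by (D2) the integral is at most $1/h_3(y)$ for some $h_3$, and
$$\mu\bigl(\pi^{-1}U_j(y,r)\bigr)\le r^{q(y)}/h_3(y).$$
Apply Lemma \ref{ext} with $G=1$ and $q=q(y)+\e$. The powers $r^{\pm q(y)}$ cancel, and (\ref{w}) gives
$$\log b_j(y)\ge k\phi(y)+\underline L(y)/C_0-3\e|\log r|-|\log h_3(y)|-C .$$
Comparing with (\ref{up}),
$$\underline L\le24NC_0\e\,\overline L+C\bigl(|\log a|+|\log(h_2h_3)|\bigr).$$
By Proposition \ref{fib} and the choice of $\e$, the first term on the right is at most $\frac12(\underline L+|\log h|)$. We absorb it and use Proposition \ref{fib} again. The result is
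\begin{equation}\label{Lbd}
L\le C\bigl(|\log a|+|\log h_4|\bigr)\quad\text{on }M
\end{equation}
for all small $a$.

\vspace{0.1in}

\emph{Step 3: removing $h_4$.} Multiply $h_4$ by a small constant, so that (\ref{Lbd}) is available for every $a\le h_4(x)$. By (\ref{Lbd}) with $a=\rho$ and Lemma \ref{reg}(a), there is an integer $K\ge1$ such that
$$P(x,\rho^K)\le\phi(x)+C\rho|\log\rho|\quad\text{whenever }0<\rho\le h_4(x).$$
Apply (D3) to the single set $M$, with exponent $K+1$. For every $x'\in M$ and small $r$, we get such a pair $(x,\rho)$ with $cr^{N'}\le\rho\le r$ and $d(x,x')<\rho^{K+1}$. By (\ref{slope}), the slope of $P_i(x',\tau)$ in $\log\tau$ is at most $Cr$ for $\tau\le(cr^{N'})^{K+1}$.

As $r$ is arbitrary, this slope is at most $C\tau^\gamma$ for small $\tau$, where $\gamma=1/(N'(K+1))$. Integrating from $\tau=0$ gives $P(x',\tau)-\phi(x')\le C\tau^\gamma$, uniformly in $x'$. Hence $\phi$ is H\"older continuous on $M$.

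Finally, let $x,x'\in\pi^{-1}(U_j')$. By \L ojasiewicz's inequality, $(x,x')$ is within distance $C|z(x)-z(x')|^c$ of a pair of points lying in one fibre. As $\phi$ is constant on fibres, it is H\"older continuous on $Y$. This proves Theorem \ref{H}.

\subsection{The proofs of Theorem \ref{B} and Corollary \ref{C}}

On a closed K\"ahler manifold, a bounded solution of a Monge-Amp\`ere equation with $L^p$ density, in a semipositive and big class, satisfies the inequality in the definition of stability \cite{GZ}. So Corollary \ref{C} follows from Theorem \ref{H}.

For Theorem \ref{B}, Proposition \ref{stab} and Theorem \ref{H} show that $u(T)-\varphi_0$ is H\"older continuous on $Y$. Hence $u(T)\in C^{\gamma_0}(X)$ for some $\gamma_0\in(0,1)$. Since $u-Ct$ decreases in $t$, the convergence is uniform by Dini's theorem.

Now suppose $[\omega_T]^n>0$. By \cite{DP}, there are $\e\in(0,1]$ and a quasi-psh $\rho\le0$ with $\omega_T+\ddb\rho\ge\e\omega_0$. Let $a=\lambda(t)$ be small. For a large $C$, the function
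$$\psi=\max\Bigl(\frac{u(t)+a\rho/\e}{1-a+a/\e}-Ca,\ \varphi_0-C\Bigr)$$
is $\omega_T$-psh, uniformly bounded, and at most $u(t)$. By (\ref{comp}),
$$u(t)\le u(T)+Ca|\log a|-a\rho/\e .$$
Average this over a coordinate ball of small radius $r$ about any point $x$. Since $e^{-c\rho}$ is integrable for some $c>0$, Jensen's inequality bounds the mean of $-\rho$ by $C|\log r|$. Since $u(t)$ is $C\omega_0$-psh, we get
$$u(x,t)\le u(x,T)+Cr^{\gamma_0}+Ca|\log a|+Ca|\log r| .$$
Take $r=a^{1/\gamma_0}$. Together with $u(t)\ge u(T)-Ca$, this is the stated rate.

By (\ref{basic}) and the boundedness of $u$, we have $\dot u(s)\le\dot u(t)+C$ for $s\ge t$. Therefore
$$\dot u(t)\ge\frac{u(T)-u(t)}{T-t}-C\ge-C|\log(T-t)| ,$$
and (\ref{metric}) gives the metric bounds. They bound the $\omega_0$-Laplacian of $u(t)$, and hence $\|u(t)-u(T)\|_{C^{\gamma_0}}$, by $(T-t)^{-C}$. Interpolating with the uniform rate, as in \cite{JS2}, gives convergence in $C^\gamma$ for small $\gamma>0$. The proof of Theorem \ref{B} is complete.

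\section{Further Remarks}

The two coefficients of $\Theta$ in Theorem \ref{A} cannot be made equal in general. Consider the flow generated by a compact shrinking K\"ahler-Ricci soliton with nonconstant potential $F$. At a critical point of $F$, the quantity $(T-t)R$ converges to a fixed multiple of the soliton's scalar curvature there. With the usual normalization $R+|\nabla F|^2-F$ is constant, so the limits at the maximum and at the minimum of $F$ differ.

For the flow (\ref{gkrf}), three questions are left open here. The first is the lower bound in Theorem \ref{A}, and with it \cite[Conjecture 5.2]{Z} in its full generality. The second is the rate in Theorem \ref{B} when $[\omega_T]^n=0$. The third is whether Theorem \ref{H} holds on every compact normal K\"ahler space. Our proof needs the finiteness of $\mu$, and gives no information without it.

\end{document}
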